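\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Harmonic diffeomorphisms from hyperbolic space\\ and from the ball onto $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Heinz's theorem fails in every dimension $n\ge3$: the hyperbolic space $\Hy^n$ and the Euclidean ball admit harmonic diffeomorphisms onto $\R^n$. The hyperbolic plane turns out to be the only homogeneous Hadamard manifold without such a map. The examples are limits of sequences in which each term differs from the previous one by a fast oscillation near infinity.
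\end{abstract}

\section{Introduction}

Harmonic diffeomorphisms have long been used to compare the geometry at infinity of two spaces. The starting point is a theorem of E.~Heinz \cite{He}: \emph{there is no harmonic diffeomorphism from the unit disk onto the Euclidean plane}. By conformal invariance, there is none from $\Hy^2$ onto $\R^2$ either. Heinz deduced Bernstein's theorem from this fact. It was extended to other target surfaces by R.~Schoen \cite{Sc} and by L.~Mazet, M.~Rodr\'iguez and H.~Rosenberg \cite{MRR}. Injectivity is essential, since proper harmonic maps into $\R^2$ exist on the disk \cite{Bo,FG}, and indeed on every open Riemann surface \cite{AL}.

In the opposite direction, P.~Collin and Rosenberg \cite{CR} obtained harmonic diffeomorphisms from $\R^2$ onto $\Hy^2$ as limits of Jenkins--Serrin graphs. F.~Mart\'in and Rodr\'iguez \cite{MR} used a limit of this kind to embed non-simply connected planar domains minimally in $\Hy^2\times\R$. Their method has three steps. One isolates a class of admissible solutions, whose boundary values are alternately $+\infty$ and $-\infty$ and for which convexity guarantees embeddedness. One then shows that an admissible solution can be changed drastically near infinity, within the class, while barely moving on a given compact set. Finally, one iterates along an exhaustion.

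Much less is known in dimension $n\ge3$, where the planar tools break down. Harmonic homeomorphisms can have critical points (J.~C.~Wood \cite{Wo}), and the Rad\'o--Kneser--Choquet theorem is false (A.~Melas \cite{Me}, R.~Laugesen \cite{La}). R.~Greene and H.~Wu \cite{GW} embedded every open Riemannian $n$-manifold properly by harmonic functions, but in $\R^{2n+1}$. The question of whether Heinz's theorem survives has two forms, because the Euclidean and hyperbolic Laplacians of the ball no longer have the same solutions. As far as we know, the Euclidean form goes back to T.~Iwaniec and J.~Onninen \cite{IO}, who asked whether a harmonic homeomorphism can map the ball onto $\R^3$. We know of no earlier answer in either form.

In this paper we settle both forms. Our main result is the following.

\begin{quote}
{\bf Theorem.} \em
\begin{enumerate}[(1)]
\item For every $n\ge3$ there is a harmonic diffeomorphism from $\Hy^n$ onto $\R^n$.
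\item More generally, a simply connected solvable Lie group with a left-invariant metric admits a harmonic diffeomorphism onto a Euclidean space if and only if it is not a hyperbolic plane.
\item For every $n\ge3$ there is a harmonic diffeomorphism from the Euclidean unit ball $\B^n$ onto $\R^n$. It can be chosen arbitrarily close to the identity on any given compact subset of $\B^n$.
\end{enumerate}
\end{quote}

Every homogeneous Hadamard manifold carries a simply transitive solvable group of isometries \cite{Hz}. So item (2) covers all of them, and in particular all symmetric spaces of non-compact type.

We do not use Jenkins--Serrin graphs themselves. What we take from \cite{CR,MR} is the general idea of iterating changes near infinity, and Lemmas~\ref{lem:main1} and~\ref{lem:main2} play the role of \cite[Lemma 3.1]{MR}. Our admissible maps send a family of curves in the domain onto nested convex curves, which are parabolas in one case and circles in the other. We slide points along these curves by amounts of alternating sign, with the sign depending on a third variable. Sliding does not affect injectivity, and convexity turns it into an outward motion. A quadratic gain from tangential displacements is familiar from N.~Nadirashvili \cite{Na} and from \cite{FG}. Our ansatz \eqref{eq:F} is also reminiscent of Wood's polynomial example. The new point is a second harmonic, with twice the frequency, which makes the outward motion monotone and keeps the Jacobian from vanishing.

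Our method says nothing about the reverse direction.

\begin{question}
Is there a harmonic diffeomorphism from $\R^n$ onto $\Hy^n$ when $n\ge3$?
\end{question}

\section{Preliminaries}

A map into $\R^n$ is harmonic when its components are harmonic functions. More generally, let $L$ be a second order elliptic operator with $L1=0$ on a manifold $M$. We call \emph{$L$-coordinates} a diffeomorphism from $M$ onto $\R^{\dim M}$ whose components are annihilated by $L$.

In all asymptotic statements the integer $k$ tends to infinity. The letters $c,C$ denote positive constants that may depend on all the data except $k$.

\subsection{Reduction to three variables}

Let $S$ be a simply connected solvable Lie group. Its connected Lie subgroups are closed and simply connected, and its quotients by connected normal subgroups are simply connected \cite[Ch.~XII]{Ho}. A left-invariant elliptic operator $L$ preserves the functions lifted from such a quotient. It therefore induces a left-invariant elliptic operator there, which we also call $L$.

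We will use a theorem of B.~Malgrange \cite{Ma}: an elliptic operator with real analytic coefficients on a connected non-compact real analytic manifold is surjective on smooth functions.

\begin{lemma}\label{lem:lift}
Let $V\ne S$ be a connected abelian normal subgroup. If $S/V$ has $L$-coordinates, then so does $S$.
\end{lemma}

\begin{proof}
The group $V$ is a vector space, and $\pi:S\to S/V$ is a trivial principal bundle. So there is a smooth map $\xi:S\to V$ with $\xi(vg)=v+\xi(g)$, and $(\pi,\xi)$ is a diffeomorphism. Since $L$ is left-invariant and kills constants, $L\xi$ is lifted from $S/V$. By Malgrange's theorem, $L\xi=L(\varphi\circ\pi)$ for some $\varphi:S/V\to V$. If $u$ gives $L$-coordinates on $S/V$, then $(u\circ\pi,\ \xi-\varphi\circ\pi)$ gives $L$-coordinates on $S$.
\end{proof}

On the half-space $\{(t,x,z)\in\R^3 : t>0\}$ we consider the operators
\begin{equation}\label{eq:L}
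\cL=\partial_t^2+\alpha(t)\,\partial_x^2+2\beta(t)\,\partial_x\partial_z+\gamma(t)\,\partial_z^2
\end{equation}
with smooth coefficients such that $\gamma>0$, $\beta^2<\alpha\gamma$ and, for some $C_0>0$,
\begin{equation}\label{eq:hyp}
\alpha\le C_0\gamma\ \text{ on }[1,\infty),\qquad t|\gamma'|\le C_0\gamma\ \text{ on }(0,\infty).
\end{equation}

\begin{lemma}\label{lem:red}
Suppose that every such operator admits $\cL$-coordinates. Then every simply connected solvable Lie group $S$ with a left-invariant metric, other than a hyperbolic plane, admits $\Delta$-coordinates.
\end{lemma}

\begin{proof}
Let $S'$ and $S''$ be the first two derived subgroups. Applying Lemma~\ref{lem:lift} along the derived series, we see that it is enough to find $\Delta$-coordinates on $S/S'$ or on $S/S''$.

In suitable linear coordinates $h_1,\dots,h_d$ on $S/S'$, the induced operator is $\sum\partial_{h_i}^2-b\,\partial_{h_d}$ with $b\ge0$. If $b=0$, the $h_i$ are $\Delta$-coordinates. If $d\ge2$, we replace $h_d$ by $h_d+\frac b2h_1^2$. So we may assume that $d=1$ and $b>0$.

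Let $\mathfrak n$ be the Lie algebra of $S'$, which is nilpotent. Take an orthonormal basis $X_i$ of $\mathfrak n$ and a unit vector $H\perp\mathfrak n$ with $\operatorname{tr}\operatorname{ad}H\geq 0$. Then $\Delta=H^2-bH+\sum X_i^2$ and $b=\operatorname{tr}\operatorname{ad}H$. Put $V=\mathfrak n/[\mathfrak n,\mathfrak n]$. If $\dim V=1$, then $\dim\mathfrak n=1$ and $S$ is a hyperbolic plane. Hence $\dim V\ge2$.

Let $D$ be the endomorphism of $V$ induced by $\operatorname{ad}H$. Writing the points of $S/S''$ as $v\exp(hH)$ with $v\in V$, we get
\[
\Delta=\partial_h^2-b\,\partial_h+\sum_i\big((e^{hD}X_i)\cdot\partial_v\big)^2 .
\]
Choose a $D^*$-invariant plane in $V^*$ and a basis $x,z$ of it. If the eigenvalues of $D^*$ on this plane are real, take $x$ to be an eigenvector for the smaller one. In all cases,
\[
\|e^{hD^*}x\|\le C\|e^{hD^*}z\|\quad\text{for }h\ge0,\qquad\text{where }\|\eta\|^2=\textstyle\sum_i\eta(X_i)^2 .
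\]
The subgroup $\{x=z=0\}\subset V$ is normal, so by Lemma~\ref{lem:lift} we may divide by it. With $t=e^{bh}$, the operator on the quotient is $b^2t^2\cL$, where $\cL$ has the form \eqref{eq:L} with
\[
\alpha=(bt)^{-2}\|e^{hD^*}x\|^2,\qquad\gamma=(bt)^{-2}\|e^{hD^*}z\|^2 .
\]
Both conditions in \eqref{eq:hyp} follow.
\end{proof}

\subsection{Admissible pairs}

Fix an operator $\cL$ as above and put $C_1=C_0+1$. Given functions $A(t,z)$ and $B(t,z)$, we consider the map
\begin{equation}\label{eq:F}
F(t,x,z)=\big(x+A,\ \ x^2-C_1z^2+2xA+B,\ \ z\big).
\end{equation}
Its components are annihilated by $\cL$ provided that
\begin{equation}\label{eq:sys}
\cL A=0,\qquad \cL B=2C_1\gamma-2\alpha-4\beta\,\partial_zA .
\end{equation}
Compose $F$ with the diffeomorphism $(y_1,y_2,y_3)\mapsto(y_1,\,y_1^2-y_2-C_1y_3^2,\,y_3)$ of $\R^3$. The result is $(x+A,G,z)$, where
\[
G=A^2-B .
\]
This proves the following criterion.

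\begin{lemma}\label{lem:crit}
Assume that $(A,B)$ solves \eqref{eq:sys}, that $\partial_tG<0$ everywhere, and that $G(\cdot,z)$ maps $(0,\infty)$ onto $\R$ for every $z$. Then $F$ gives $\cL$-coordinates.
\end{lemma}

For each integer $k\ge1$, fix a positive decreasing solution $e_k$ of $e''=k^2\gamma e$ on $(0,\infty)$. It is obtained as the limit, when $R\to\infty$, of the solutions with $e(1)=1$ and $e(R)=0$. The function $e_k$ is convex, and $\cL(e_k\cos kz)=0$. Put $v_k=-e_k'/e_k>0$. We need the classical Liouville--Green approximation in the following form.

\begin{lemma}\label{lem:wkb}
We have $v_k(t)\le1+k^2\int_t^{t+1}\gamma$ for all $t>0$. Moreover, uniformly on compact intervals,
\[
v_k=k\sqrt\gamma+\frac{\gamma'}{4\gamma}+O(1/k).
\]
\end{lemma}

\begin{proof}
By convexity, $-e_k'(t+1)\le e_k(t)$. The first assertion follows by integrating the equation over $[t,t+1]$.

Let $\bar v=k\sqrt\gamma+\gamma'/(4\gamma)$ and fix an interval $[t_1,t_2+1]$. There we have $v_k'=v_k^2-k^2\gamma$ and $\bar v'=\bar v^2-k^2\gamma+O(1)$. So $\delta=v_k-\bar v$ satisfies $\delta'=(v_k+\bar v)\delta+O(1)$, with $v_k+\bar v\ge ck$. We integrate backwards from $t_2+1$, where $\delta=O(k^2)$. This gives $|\delta|\le Ck^2e^{-ck}+C/k$ on $[t_1,t_2]$.
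\end{proof}

Let $W(t)=1+\int_1^{\max\{t,1\}}\gamma$.

\begin{definition}\rm
Let $0<T\le1$. A real solution $(A,B)$ of \eqref{eq:sys} on $\{t>0\}$ is a \emph{$T$-admissible pair} when:
\begin{enumerate}
\item $A$ is a finite linear combination of the functions $e_j(t)\cos jz$, and $B$ is $2\pi$-periodic in $z$;
\item $\inf_{t\ge T}\,(-\partial_tG)/W>0$.
\end{enumerate}
\end{definition}

Let $B_0(t)$ solve $B_0''=2C_1\gamma-2\alpha$ with $B_0'(1)=1$. By \eqref{eq:hyp}, $B_0'\ge W$ on $[1,\infty)$. Thus $(0,B_0)$ is a $1$-admissible pair.

\subsection{A harmonic fibration of the ball}

Let $n\ge3$. We write the points of $\R^n=\mathbb C\times\R^{n-2}$ as $p=(w,y)$, and we put $r=|w|$, $s=|y|$ and $\Sigma=\{r=0,\ s=1\}$. For $\lambda>0$ we define the $\R^{n-2}$-valued map
\[
Z(p)=y+\lambda\int_{1\le|\eta|\le2}\eta\,\Gamma\,d\eta,\qquad \Gamma=|p-(0,\eta)|^{2-n},\quad\eta\in\R^{n-2}.
\]
It is harmonic in a neighborhood of $\overline{\B^n}-\Sigma$.

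\begin{lemma}\label{lem:Z}
For small $\lambda$, the following holds.
\begin{enumerate}[(i)]
\item The map $(w,Z)$ is a diffeomorphism from $\B^n$ onto a domain of the form $\{(w,\xi):\xi\in\R^{n-2},\ |w|<R(\xi)\}$, with $R>0$. Along each fiber of $Z$, $|p|\to1$ as $r\to R(\xi)$.
\item On $\overline{\B^n}-\Sigma$ there is a vector field $Y=r\partial_r+V(r,y)\cdot\partial_y$ with
\[
YZ=0,\qquad|Y|\le2n,\qquad Y\log|p|\ge r^2\quad(p\neq0).
\]
In the coordinates $(w,Z)$ it is $r\partial_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=\int_{1\le|\eta|\le2}\Gamma\,d\eta$. Since $\partial_y\Gamma=-\partial_\eta\Gamma$, integration by parts gives
\[
D_yZ=(1+\lambda U)I+\lambda\int_{|\eta|=1}\eta\otimes\eta\,\Gamma-\frac\lambda2\int_{|\eta|=2}\eta\otimes\eta\,\Gamma .
\]
For $n=3$ the last two integrals are sums over two points. The last one is bounded on $\overline{\B^n}$. Hence, for small $\lambda$, the symmetric matrix $D_yZ$ satisfies $D_yZ\ge(\frac12+\lambda U)I$. On the other hand,
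\begin{equation}\label{eq:rG}
r\partial_r\Gamma=-(n-2)\,r^2|p-(0,\eta)|^{-n},
\end{equation}
so $|r\partial_rZ|\le2(n-2)\lambda U$. We put $V=-(D_yZ)^{-1}r\partial_rZ$. Then $YZ=0$ and $|Y|\le2n$.

By symmetry, $Z=\zeta(r,s)\,y/s$ with $\zeta(r,0)=0$, and we have just seen that $\partial_s\zeta>0$. Pair each $\eta$ with its reflection in $y^\perp$. The one with $\eta\cdot y>0$ is closer to $p$, so \eqref{eq:rG} gives $\partial_r\zeta\le0$. Consequently $V\cdot y\ge0$, and $Y\log|p|\ge r^2/|p|^2\ge r^2$.

The kernel $|y-\eta|^{2-n}$ is not integrable near $\eta=y$ in a half-space of $\R^{n-2}$. Hence $\zeta(0,s)$ increases from $0$ to $\infty$ on $[0,1)$. The level curves of $\zeta$ in the quarter disk solve $ds/dr=-\partial_r\zeta/\partial_s\zeta\ge0$. Followed backwards, each of them stays in the quarter disk and reaches the axis $r=0$. Followed forwards, it reaches the unit circle at a point with $r>0$. So each level set $\{\zeta=\text{const}\ge0\}$ is a single graph over an interval $0\le r<R$. Together with $D_yZ>0$, this proves (i). The last assertion in (ii) holds because $Y$ moves $w$ radially, $Yr=r$ and $YZ=0$.
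\end{proof}

Let $\mathbf B$ be the closed unit ball of $\R^4\times\R^{n-2}$. We keep the letters $p$, $y$, $\Sigma$ there, and $r$ now denotes the norm of the first factor. The formula for $Y$ defines a vector field on $\mathbf B-\Sigma$ with the same bounds. For a complex function $g(r,y)$ we have, in $\R^n$,
\[
\Delta(wg)=w\Big(g_{rr}+\frac3r\,g_r+\Delta_yg\Big).
\]
So $wg$ is harmonic in $\B^n$ whenever $g$ is harmonic in the interior of $\mathbf B$.

\begin{definition}\rm
A smooth function $g:\mathbf B\to\mathbb C-\{0\}$ is \emph{admissible} when it is harmonic, depends only on $(r,y)$, and satisfies $\inf_{\mathbf B-\Sigma}\,(1+Y\log|g|)>0$.
\end{definition}

The constant function $1$ is admissible.

\subsection{Oscillating boundary values}

On $\mathbf B$ we put
\[
\tau=1-|p|,\qquad\Phi=\sqrt{|p|^2-y_1^2}+iy_1 .
\]
The function $\Phi$ is smooth where $r>0$. It is homogeneous of degree one, and $|\Phi|=|p|$, $|d\Phi(v)|\le|v|$ and $\nabla\Phi\cdot\nabla\Phi=0$. The next lemma is a standard boundary layer expansion.

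\begin{lemma}\label{lem:layer}
Let $b:\mathbf B\to\mathbb C$ be smooth and vanish for $r\le r_0$, where $r_0>0$. The harmonic function with boundary values $b\Phi^k$ has the form
\[
(b+\tau b_1)\Phi^k+R_k .
\]
Here $b_1$ is smooth, independent of $k$, zero for $r\le r_0$, and $|b_1|\le C(|b|+|\nabla b|)$. The remainder $R_k$ vanishes on $\partial\mathbf B$ and tends to $0$ in $C^1(\mathbf B)$. The same holds with $\overline\Phi$ in place of $\Phi$.
\end{lemma}

\begin{proof}
We have $\Delta(b\Phi^k)=\Phi^k(\Delta b+k\,\mathcal Tb)$, where $\mathcal Tb=(2\nabla b\cdot\nabla\Phi+b\Delta\Phi)/\Phi$. By homogeneity, $\mathcal T(\tau b_1)=\tau\mathcal Tb_1-2b_1/|p|$. We take $b_1=\frac12|p|\,\mathcal Tb$, so that $\mathcal T(b+\tau b_1)=\tau\mathcal Tb_1$. Then
\[
|\Delta R_k|\le C(1+k\tau)|p|^k .
\]
The right-hand side is uniformly bounded and tends to $0$ at interior points. So $\Delta R_k\to0$ in $L^m$ for every finite $m$. The $W^{2,m}$ estimate for the Dirichlet problem \cite[Lemma 9.17]{GT}, with $m>n+2$, gives $R_k\to0$ in $C^1$.
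\end{proof}

\section{Main Theorem}

We start with two approximation lemmas. Each one replaces an admissible object by another that is close to it on a prescribed set and larger near infinity. In both, the size of the step does not depend on the object being modified. This is what allows us to iterate, even though the derivatives become larger and larger.

Define $\kappa\in(0,1)$ by $\kappa^{-C_0/4}=4/3$. By \eqref{eq:hyp},
\begin{equation}\label{eq:kappa}
\frac34\le\Big(\frac{\gamma(t)}{\gamma(t')}\Big)^{1/4}\le\frac43\qquad\text{whenever }\ \kappa\le t/t'\le1/\kappa .
\end{equation}

\begin{lemma}\label{lem:main1}
Let $(A,B)$ be a $T$-admissible pair and let $\varepsilon,R>0$. There is a $\kappa T$-admissible pair $(\widetilde A,\widetilde B)$ such that, with $\widetilde G=\widetilde A^2-\widetilde B$:
\begin{enumerate}
\item $|\widetilde A-A|+|\widetilde B-B|+|\widetilde G-G|<\varepsilon$ and $|\partial_t(\widetilde G-G)|<\varepsilon W$ on $\{t\ge T\}$;
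\item $\widetilde G>R$ on $\{t=\kappa T\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By periodicity and continuity, there are $T_0\in(\kappa T,T)$ and $\mu>0$ such that $-\partial_tG\ge\mu W$ for $t\ge T_0$. Write $A=\sum_{j=1}^Ja_j(t)\cos jz$. Put $E_l=e_l/e_l(T_0)$ and, for $k>J$, abbreviate $E=E_k$. We define
\begin{align*}
\widetilde A&=A+E\cos kz,\\
\widetilde B&=B+\tfrac12E_{2k}\cos2kz+\sum_{j,\pm}a_j(T_0)\,E_{k\pm j}\cos\big((k\pm j)z\big)+P(t)\sin kz .
\end{align*}
This pair solves \eqref{eq:sys} provided that $P''-k^2\gamma P=4k\beta E$. We take $P=E\sigma$, where
\[
\sigma(T_0)=0,\qquad\sigma'(t)=-\frac{4k}{E(t)^2}\int_t^\infty\beta E^2 .
\]
For $t\ge\kappa T$ we have $|\beta|\le C\gamma$. Also $k^2\gamma E^2\le(EE')'$ and $EE'<0$. So the integral converges and $|\sigma'|\le Cv_k/k$. It follows that, for $t\ge\kappa T$,
\begin{equation}\label{eq:P}
|P|\le\frac Ck\,E\,|\log E|,\qquad|P'|\le\frac Ck\,v_k\,E\,(1+|\log E|).
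\end{equation}
A direct computation gives
\[
\widetilde G=G+Q+\Xi-P\sin kz,
\]
where
\begin{align*}
Q&=E^2\cos^2kz-\tfrac12E_{2k}\cos2kz,\\
\Xi&=\sum_{j,\pm}\big(a_j(t)E-a_j(T_0)E_{k\pm j}\big)\cos\big((k\pm j)z\big).
\end{align*}
We study two regions separately.

\medskip\noindent{\it The region $t\ge T$.}
The $E_l$ are positive, convex and decreasing. By Lemma~\ref{lem:wkb}, those that occur above satisfy $E_l+|E_l'|\le Ce^{-ck}$ on the whole region. For the same reason the $a_j$ and $a_j'$ are bounded there. By \eqref{eq:hyp} we have $\int_t^{t+1}\gamma\le CW(t)$, and hence $v_k\le Ck^2W$. Then \eqref{eq:P} gives $|P|=o(1)$ and $|P'|\le o(1)W$, uniformly. So item 1 holds for large $k$, and $-\partial_t\widetilde G\ge\mu W/2$ in this region.

\medskip\noindent{\it The region $\kappa T\le t\le T$.}
Here Lemma~\ref{lem:wkb} gives
\[
E_l(t)=\Big(\frac{\gamma(T_0)}{\gamma(t)}\Big)^{1/4}\exp\Big(-l\int_{T_0}^t\sqrt\gamma\Big)\big(1+O(1/l)\big).
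\]
Thus $E_{2k}=\theta E^2(1+O(1/k))$, where $\theta=(\gamma(t)/\gamma(T_0))^{1/4}$ lies in $[\frac34,\frac43]$ by \eqref{eq:kappa}. The key inequality is
\[
\Theta:=\cos^2kz-\frac\theta2\cos2kz=\frac\theta2+(1-\theta)\cos^2kz\ \ge\ \frac13 .
\]
Both $E^2$ and $E_{2k}$ have logarithmic derivative $-2k\sqrt\gamma+O(1)$. Therefore, for large $k$,
\begin{equation}\label{eq:Q}
\begin{aligned}
Q&=E^2\big(\Theta+O(1/k)\big)\ge cE^2,\\
-\partial_tQ&=2k\sqrt\gamma\,E^2\big(\Theta+O(1/k)\big)\ge ckE^2 .
\end{aligned}
\end{equation}

Each coefficient of $\Xi$ is the product of $E$ and the function
\[
a_j(t)-a_j(T_0)E_{k\pm j}/E_k .
\]
This function vanishes at $T_0$. Its derivative is bounded independently of $k$, because $v_{k\pm j}-v_k=O(1)$. Since $ck\le v_k\le Ck$, we also have $ck|t-T_0|\le|\log E|\le Ck$. Together with \eqref{eq:P}, this yields
\begin{equation}\label{eq:Xi}
|\Xi|+|P|\le CE,\qquad|\partial_t\Xi|+|P'|\le CE\,(1+|\log E|).
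\end{equation}
From \eqref{eq:Q} and \eqref{eq:Xi},
\[
-\partial_t\widetilde G\ \ge\ -\partial_tG+ckE^2-CE\,(1+|\log E|).
\]
We claim that the right-hand side is positive for large $k$.
\begin{itemize}
\item Suppose $E\le k^{-1/3}$. Then $t>T_0$, so $-\partial_tG\ge\mu$. The last term tends to $0$ uniformly.
\item Suppose $E\ge k^{-1/3}$. Then the last term is at most $Ck^{1/3}(1+\log k)E^2$ in absolute value, which is less than $ckE^2/2$. The other half satisfies $ckE^2/2\ge ck^{1/3}/2$, and it exceeds the maximum of $|\partial_tG|$ on the region.
\end{itemize}
So $(\widetilde A,\widetilde B)$ is $\kappa T$-admissible. Finally, $E(\kappa T)\to\infty$ because $\kappa T<T_0$. Since $\widetilde G\ge G+cE^2-CE$, item 2 holds for large $k$.
\end{proof}

In the ball, the parabolas are replaced by circles.

\begin{lemma}\label{lem:main2}
For each $r_0\in(0,\frac12]$ there is $\Lambda>1$ with the following property. Given an admissible function $g$, a compact set $K$ in the interior of $\mathbf B$ and $\varepsilon>0$, there is an admissible function $\widetilde g$ such that:
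\begin{enumerate}
\item $\|\widetilde g-g\|_{C^1(K)}<\varepsilon$;
\item $|\widetilde g|\ge\Lambda|g|$ on $\partial\mathbf B\cap\{r\ge2r_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth function $\chi(r)$ with values in $[0,1]$, equal to $0$ for $r\le r_0$ and to $1$ for $r\ge2r_0$. Put $\delta=(r_0^3/n)^{1/2}$ and $a=\delta\chi^2$, so that $|\nabla a|\le C\sqrt a$. Let $q=|p|^k$ and
\[
\psi=1+ia\re\Phi^k-\tfrac14a^2\re\Phi^{2k}.
\]
We define $\widetilde g$ as the harmonic function with boundary values $g\psi$. It is smooth on $\mathbf B$, and by uniqueness it depends only on $(r,y)$.

Using $2(\re\Phi^k)^2=q^2+\re\Phi^{2k}$, we obtain
\begin{equation}\label{eq:psi}
|\psi|^2=1+\tfrac12a^2q^2+\tfrac1{16}a^4\big(\re\Phi^{2k}\big)^2 .
\end{equation}
In particular $1\le|\psi|^2\le2$, and item 2 holds with $\Lambda=(1+\delta^2/2)^{1/2}$.

We now differentiate \eqref{eq:psi} along $Y$. On the support of $a$ we have $|p|\ge r_0$, and Lemma~\ref{lem:Z} gives $Y\log|p|\ge r_0^2$ and $|Y\Phi|\le2n$. Hence
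\[
Y|\psi|^2\ \ge\ k\,r_0^2\,a^2q^2-\frac{nk}{2r_0}\,a^4q^4-Caq\ \ge\ \frac{r_0^2}2\,k\,(aq)^2-Caq ,
\]
by the choice of $\delta$. Therefore
\begin{equation}\label{eq:gain}
Y\log|\psi|\ge ck(aq)^2-Caq .
\end{equation}

It remains to estimate the error $e=\widetilde g-g\psi$. We apply Lemma~\ref{lem:layer} to the four oscillating terms of $g\psi$. Their amplitudes $b$ satisfy $|b|+|\nabla b|\le C\sqrt a$, and each remainder is bounded by $\tau$ times the maximum of its gradient. So, uniformly on $\mathbf B$,
\[
|e|\le\tau\big(C\sqrt a\,q+o(1)\big),\qquad|\nabla e|\le C\sqrt a\,q\,(1+k\tau)+C\tau q+o(1).
\]
Since $k\tau\le-\log q$, we have $k\tau q\le1$ and $q(1+k\tau)\le2\sqrt q$. Also $|\nabla(g\psi)|\le C(1+kq)$. We conclude that $e\to0$ uniformly and that
\[
|\nabla e|+|e|\,|\nabla(g\psi)|\le C\sqrt{aq}+o(1).
\]
The function $|g\psi|$ is bounded below independently of $k$. So $\widetilde g=g\psi\,(1+e/(g\psi))$ has no zeros for large $k$. As $Y$ is bounded and $aq\le1$, \eqref{eq:gain} gives
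\[
Y\log|\widetilde g|\ \ge\ Y\log|g|+ck(aq)^2-C\sqrt{aq}-o(1)\qquad\text{on }\mathbf B-\Sigma .
\]
The infimum of $ck\sigma^2-C\sqrt\sigma$ over $\sigma\ge0$ tends to $0$ as $k\to\infty$. Hence $\widetilde g$ is admissible for large $k$. Finally, $kq\to0$ uniformly on $K$, so $\psi\to1$ and $e\to0$ in $C^1(K)$. This proves item 1.
\end{proof}

We can now pass to the limit.

\begin{theorem}\label{th:main}
\begin{enumerate}[(1)]
\item For every $n\ge3$ there is a harmonic diffeomorphism from $\Hy^n$ onto $\R^n$.
\item A simply connected solvable Lie group with a left-invariant metric admits a harmonic diffeomorphism onto a Euclidean space if and only if it is not a hyperbolic plane.
\item Let $n\ge3$, let $K\subset\B^n$ be compact and let $\varepsilon>0$. There is a harmonic diffeomorphism $u$ from the Euclidean ball $\B^n$ onto $\R^n$ with $|u(p)-p|<\varepsilon$ on $K$.
\end{enumerate}
\end{theorem}

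\begin{proof}
Item (1) is a particular case of (2), and the ``only if'' part of (2) is Heinz's theorem. By Lemma~\ref{lem:red}, the ``if'' part follows from the next claim.

\begin{claim}\label{cl:1}
Every operator \eqref{eq:L} satisfying \eqref{eq:hyp} admits $\cL$-coordinates.
\end{claim}

Let $T_j=\kappa^j$. We construct $T_j$-admissible pairs $(A_j,B_j)$, starting from $A_0=0$ and the function $B_0$ of Section 2.2. Given the $j$-th pair, put
\[
G_j=A_j^2-B_j,\qquad\mu_j=\inf_{t\ge T_j}\frac{-\partial_tG_j}{W},\qquad\varepsilon_j=2^{-j-2}\min\{1,\mu_0,\dots,\mu_j\}.
\]
The next pair is given by Lemma~\ref{lem:main1} with $\varepsilon=\varepsilon_j$ and $R=j+1$.

The pairs converge locally uniformly on $\{t>0\}$ to a pair $(A,B)$. The associated maps \eqref{eq:F} solve a linear elliptic equation, so the convergence is smooth and $(A,B)$ solves \eqref{eq:sys}. Summing the errors from step $i\ge1$ on, we find that $G=A^2-B$ satisfies
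\[
-\partial_tG\ge\mu_i/2\ \text{ on }\{t\ge T_i\},\qquad G>i-1\ \text{ on }\{t=T_i\}.
\]
Thus $\partial_tG<0$ everywhere, $G\to+\infty$ as $t\to0$, and $G\to-\infty$ as $t\to\infty$. Lemma~\ref{lem:crit} now proves Claim~\ref{cl:1}.

\medskip

We turn to item (3). Fix $\lambda$ so small that Lemma~\ref{lem:Z} applies and $|Z-y|<\varepsilon/2$ on $K$. Let $K_\rho=\{|p|\le\rho\}\subset\mathbf B$, and choose $\rho_0<1$ so that $K\subset\{|p|\le\rho_0\}$.

\begin{claim}\label{cl:2}
There are radii $\rho_j\nearrow1$ and a nowhere vanishing harmonic function $g(r,y)$ in the interior of $\mathbf B$ such that:
\begin{enumerate}[(a)]
\item $1+Y\log|g|>0$ everywhere;
\item $r|g|>j$ on $\{|p|=\rho_j,\ r\ge1/j\}$, for every $j\ge1$;
\item $|g-1|<\varepsilon/2$ on $K_{\rho_0}$.
\end{enumerate}
\end{claim}

Start with $g_0=1$. Suppose that an admissible $g_{j-1}$ and the radii $\rho_0<\dots<\rho_{j-1}$ are given. We apply Lemma~\ref{lem:main2} finitely many times, always with $r_0=1/(2j)$. Since $\Lambda$ depends only on $r_0$ and $n$, we reach an admissible $g_j$ with $r|g_j|>j$ on $\partial\mathbf B\cap\{r\ge1/j\}$. We can take it as close as we wish to $g_{j-1}$ in $C^1(K_{\rho_{j-1}})$. By continuity, there is $\rho_j\in(\max\{\rho_{j-1},1-1/j\},1)$ for which $g_j$ satisfies the inequality in (b).

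On $K_{\rho_j}$, the absence of zeros, condition (a) and the $j$-th condition in (b) are open in the $C^1$ topology. So is condition (c) on $K_{\rho_0}$. We choose the errors summable, and so small that for every $j$ the sum of those made after step $j$ preserves these conditions. Then the $g_j$ converge to a harmonic function $g$ as required. This proves Claim~\ref{cl:2}.

Now define $u=(wg,Z):\B^n\to\mathbb C\times\R^{n-2}$. This map is harmonic, and $|u(p)-p|<\varepsilon$ on $K$. In the coordinates $(w,\xi)$ of Lemma~\ref{lem:Z}, it has the form
\[
(w,\xi)\longmapsto\big(w\,g_\xi(|w|),\ \xi\big),\qquad|w|<R(\xi),
\]
and $Y=r\partial_r$. Its Jacobian in these coordinates is $|g|^2(1+Y\log|g|)$, which is positive by (a), also at $w=0$.

Fix $\xi$. By (a), the function $r\mapsto r|g_\xi(r)|$ is strictly increasing, and it vanishes at $r=0$. Along the fiber, $|p|\to1$ as $r\to R(\xi)>0$. So for all large $j$ the fiber meets the set $\{|p|=\rho_j,\ r\ge1/j\}$. By (b), $r|g_\xi(r)|\to\infty$ as $r\to R(\xi)$. Each circle $\{|w|=r\}$ is mapped bijectively onto the circle of radius $r|g_\xi(r)|$. Hence $u$ maps the fiber bijectively onto $\mathbb C\times\{\xi\}$. Being a bijective local diffeomorphism, $u$ is a diffeomorphism onto $\R^n$.
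\end{proof}

We close with some comments on the examples.

\begin{remark}\rm
The case $\alpha=\gamma=1$, $\beta=0$ of Claim~\ref{cl:1} gives a harmonic diffeomorphism from the Euclidean half-space onto $\R^3$. By keeping the additional coordinates unchanged, we get one in every dimension $n\ge3$.
\end{remark}

\begin{remark}\rm
For many groups, the proof of Lemma~\ref{lem:red} already produces the map and no limit is needed. For instance, let $(x,t)$ be half-plane coordinates on $\Hy^2$ and let $s\in\R$. Then $(x,\ s,\ s^2+2\log t)$ is a harmonic diffeomorphism from $\Hy^2\times\R$ onto $\R^3$. The iteration is used only for non-unimodular groups whose derived subgroup has codimension one, such as the rank one symmetric spaces. There it needs one variable to slide along and a second one to oscillate in. The hyperbolic plane is the only such group that lacks the second variable.
\end{remark}

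\end{document}
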